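\documentclass[12pt]{amsart}

\usepackage{geometry}
\usepackage{amsthm,amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{restateA}{Theorem \ref{thm:process}}
\newtheorem*{restateB}{Theorem \ref{thm:threshold}}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Gnp}{\mathcal{G}_{n,p}}

\begin{document}
\title{The Exact Genus of a Random Graph}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 05C10; Secondary 05C80}

\begin{abstract}
Archdeacon and Grable, and R\"odl and Thomas, showed in 1995 that for $p\gg n^{-1/2}$ the genus of $G\in\Gnp$ is within a factor $1+o(1)$ of the lower bound given by Euler's formula. We determine when this bound is attained exactly. Asymptotically almost surely, every graph of the random graph process with $m\geq1$ edges, each lying in at least two triangles, has genus $\lceil (m-3n+6)/6\rceil$ and non-orientable genus $\lceil (m-3n+6)/3\rceil$. In $\Gnp$ these formulas have a sharp threshold at $np^2=\frac32\log n+\frac32\log\log n$.
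\end{abstract}

\maketitle

\section{Introduction}

The {\em genus} $g(G)$ of a graph $G$ is the least number of handles that must be added to the sphere before $G$ can be drawn without crossings. The {\em non-orientable genus} $\widetilde g(G)$ is defined in the same way with crosscaps. If $G$ is simple and connected, with $n\geq3$ vertices and $m$ edges, then Euler's formula gives
\begin{equation}\label{eq:euler}
g(G)\geq\biggl\lceil\frac{m-3n+6}{6}\biggr\rceil\quad\text{and}\quad
\widetilde g(G)\geq\biggl\lceil\frac{m-3n+6}{3}\biggr\rceil .
\end{equation}
Equality requires an embedding in which all but at most five faces are triangles. The Map Color Theorem of Ringel and Youngs \cite{Ri} says that equality holds for complete graphs, with the exception of $\widetilde g(K_7)$. For general graphs the genus is NP-hard to compute \cite{Th}. The monograph \cite{MT} covers the background.

We consider the random graph $\Gnp$, in which every edge is present independently with probability $p$. We also consider the {\em random graph process}, in which the edges of $K_n$ are ordered uniformly at random and $G(m)$ consists of the first $m$ of them. An event holds {\em a.a.s.} if its probability tends to $1$ as $n\to\infty$. The first-order behaviour of the genus is classical.

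\begin{theorem}[Archdeacon and Grable \cite{AG}; R\"odl and Thomas \cite{RT}]\label{thm:old}
If $p\gg n^{-1/2}$, then $G\in\Gnp$ a.a.s.\ satisfies
\[
g(G)=(1+o(1))\frac{pn^2}{12}\quad\text{and}\quad \widetilde g(G)=(1+o(1))\frac{pn^2}{6}.
\]
\end{theorem}

Sparser random graphs were treated in \cite{RT} and by Dowden, Kang and Krivelevich \cite{DKK}. Jing and Mohar proved bipartite analogues \cite{JM1} and extended the method to approximate the genus of every dense graph \cite{JM2}. These results leave an error of order $o(m)$. Our main theorem removes the error from Theorem \ref{thm:old}, and it does so from the moment when the obvious local obstruction disappears.

\begin{theorem}\label{thm:process}
A.a.s., the following holds for all $m\geq1$ simultaneously. If every edge of $G(m)$ lies in at least two triangles, then
\[
g(G(m))=\biggl\lceil\frac{m-3n+6}{6}\biggr\rceil\quad\text{and}\quad
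\widetilde g(G(m))=\biggl\lceil\frac{m-3n+6}{3}\biggr\rceil .
\]
\end{theorem}

In particular, $G(m)$ triangulates an orientable surface if and only if $m\equiv 3n\pmod 6$ and every edge lies in two triangles. For non-orientable surfaces the congruence is $m\equiv0\pmod3$. We also obtain the sharp threshold.

\begin{theorem}\label{thm:threshold}
Let $G\in\Gnp$, where $p\geq 2\log n/n$ and $np^2=\frac32\log n+\frac32\log\log n+c_n$.
\begin{itemize}
\item[\rm(a)] If $c_n\to\infty$, then a.a.s.\ both bounds in \eqref{eq:euler} are attained.
\item[\rm(b)] If $c_n\to-\infty$, then a.a.s.\ neither of them is attained.
\end{itemize}
\end{theorem}

A triangular embedding covers every edge by two triangles, so the problem is close to that of triangle decompositions. Delcourt, Kelly and Postle \cite{DKP} applied absorption to triangle packings of $\Gnp$ with $p\geq n^{-1/3+\varepsilon}$. For fractional decompositions the order of the threshold was found recently by Tran \cite{Tr}; see also \cite{JS}. In our range, absorbers of bounded size are not available. A triangulated closed surface with $s$ vertices has at least $3s-6$ edges, so for $p=n^{-1/2+o(1)}$ almost no edge lies in a small one. Moreover, the triangles at each vertex must form a single cycle.

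As in \cite{AG,RT,JM1}, we start with an embedding in which most faces are triangles; the other faces are called holes. We single out a set $B$ of triangular faces. The edges of $B$ can typically be split into triangles in very many other ways, and passing from one splitting to another allows us to shorten a hole. This works wherever $B$ has about the expected number of triangles. We move the holes away from the remaining places, and the cost of doing so is outweighed by the improbability of such places. It follows that only an exponentially small proportion of all sets $B$ fail to remove the holes, and a first moment count finishes the proof. The use of a nearly maximal number of decompositions is inspired by the work on Shamir's problem by Johansson, Kahn and Vu \cite{JKV} and by Kahn \cite{Ka}.

Section 2 contains definitions and tools. In Section 3 we state the main technical result, Theorem \ref{thm:frame}, and introduce the potential used in its proof. Section 4 shows how to shorten holes. Section 5 shows how to move them and proves Theorem \ref{thm:frame}. Theorems \ref{thm:process} and \ref{thm:threshold} are proved in Section 6.

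\section{Preliminaries}

Throughout, $V=\{1,\dots,n\}$, $n$ is large, and logarithms are natural. Standard probabilistic tools, including Janson's lower tail inequality and the Local Lemma, are taken from \cite{AS,JLR}.

\subsection{Darts and faces}
A {\em dart} is a directed edge between two vertices of $V$. Different darts may have the same ends. A {\em gluing} of a finite set of darts is a permutation $\tau$ such that $\tau(a)$ enters the vertex which $a$ leaves. The pair $(a,\tau(a))$ is a {\em joint} at this vertex. A {\em face system} is a partition of the darts into closed walks, called {\em faces}; we also view it as a permutation of the darts. Two consecutive darts $(a,b)$ of a face form a {\em corner} at the head of $a$. A {\em triangle} $(u,v,w)$ consists of darts $uv$, $vw$ and $wu$.

The corners and joints at a vertex link up alternately into cycles. The face system is {\em proper} if there is exactly one cycle at each vertex. A connected graph has two opposite darts for each edge, glued to each other at both ends, and its proper face systems are its orientable 2-cell embeddings \cite[Section 3.2]{MT}.

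Following \cite{RT}, a {\em blossom} of a family of dart-disjoint closed walks is a cycle formed by joints and by corners of the family. If there is none, the corners form paths, which we call {\em fans}. A blossom-free family can be {\em contracted}: we delete its darts and replace each fan, together with the joints at its two ends, by a single joint. The proper face systems containing the family correspond bijectively to the proper face systems of the contraction.

\begin{lemma}\label{lem:corner}
Let $\sigma$ be a proper face system, let $a$ enter $v$, let $b$ leave $v$, and suppose $\tau(b)\neq a$. Let $c$ be either $\tau(b)$ or $\tau^{-1}(a)$. By re-pairing the corners at $v$ that contain $a$, $b$ or $c$ we can obtain a proper face system with the corner $(a,b)$. The new system depends only on $\sigma,a,b,c$.
\end{lemma}

\begin{proof}
Suppose that $(a,b')$ and $(a',b)$ are different corners. Replacing them by $(a,b)$ and $(a',b')$ splits the cycle at $v$ into two, one through each new corner. The corner containing $c$ is next to $(a,b)$. The same exchange between this corner and $(a',b')$ joins the two cycles again.
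\end{proof}

\subsection{Matchings and expanders}
Call a sequence of linear 3-uniform hypergraphs {\em $(M,\Delta)$-regular} if they have $(1+o(1))M$ vertices, maximum degree $O(\Delta)$, and all but $o(M)$ degrees equal to $(1+o(1))\Delta$, where $\Delta\to\infty$. We need a counting form of the R\"odl nibble.

\begin{lemma}\label{lem:nibble}
For some $t=(1-o(1))M/3$, an $(M,\Delta)$-regular hypergraph has at least $(\Delta/e^2)^te^{-o(M)}$ matchings of size $t$.
\end{lemma}

\begin{proof}
Fix a small $x>0$ and mark each hyperedge with probability $x/\Delta$. By the usual second moment calculation \cite[Section 4.7]{AS}, a.a.s.\ $(1+o(1))xM/3$ hyperedges are marked, and deleting their vertices leaves an $(e^{-x}M,e^{-2x}\Delta)$-regular hypergraph. The expected number of marked hyperedges meeting another one is at most $(1+o(1))x^2M$. So with probability at least $1/3$ we can also select a matching of $t_0=\lfloor(1-7x)xM/3\rfloor$ marked hyperedges, with at most $3x^2M$ others marked.

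A given matching arises with probability at most $(x/\Delta)^{t_0}e^{-(1-x')t_0}$, where $x'\to0$ as $x\to0$. Hence at least $\frac13(e^{1-x'}\Delta/x)^{t_0}$ matchings arise. Fix one remaining hypergraph for each of them and repeat, for $\lceil x^{-2}\rceil$ rounds. Round $j$ contributes $t_j=(1+o(1))e^{-jx}t_0$ hyperedges. Put $t=\sum t_j=(1-O(x))M/3$. A matching can be distributed among the rounds in at most $\prod_j(t/t_j)^{t_j}$ ways, and $t/t_j=(1+O(x))e^{jx}/x$. Thus the number of matchings is at least
\[
e^{-O(x+x')M}\prod_j\bigl(e\Delta e^{-3jx}\bigr)^{t_j}.
\]
Since $\sum_j jxt_j=(1+O(x))t$, it remains to let $x\to0$ slowly.
\end{proof}

A graph is {\em $\ell$-joined} if there is an edge between any two disjoint sets of $\ell$ vertices. We use the following theorem, in the Hamilton-connected form given in the concluding section of \cite{DMMPS}.

\begin{theorem}[Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and Sudakov \cite{DMMPS}]\label{thm:ham}
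Let $K$ be a sufficiently large constant. Suppose that a graph on $s\geq3$ vertices is $\lceil s/2K\rceil$-joined and that every set $X$ with $|X|<s/2K$ has at least $K|X|$ neighbours outside $X$. Then any two vertices are the ends of a Hamilton path.
\end{theorem}

We also use the extendability method of Glebov, Johannsen and Krivelevich; see \cite[Section 3.1]{Mo}. A subgraph $F$ of $\Gamma$ is {\em $(k,\ell)$-extendable} if its degrees are at most $k$ and every set $X$ of at most $2\ell$ vertices has at least $(k-1)|X|-\sum_{x\in X\cap V(F)}(\deg_Fx-1)$ neighbours outside $F$. Here the neighbours may belong to $X$. This property survives the deletion of a leaf and the addition of an edge between two vertices of $F$ of degree less than $k$. If $k\geq3$, $\Gamma$ is $\ell$-joined and $|V(F)|\leq|V(\Gamma)|-(2k+3)\ell$, then at any vertex of $F$ of degree less than $k$ some new leaf can be added without losing the property.

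\begin{lemma}\label{lem:link}
The following holds for some constant $k_0$. Let $\Gamma$ be $\ell$-joined and let $U\subseteq V(\Gamma)$ have $|U|\geq k_0^2\ell$. Suppose that every set $X$ of at most $2\ell$ vertices has at least $k_0|X|$ neighbours in $U$. Let $h\geq1$, and let $s_1,\dots,s_h$ and $t_1,\dots,t_h$ be two lists of vertices outside $U$, each without repetitions. Then there are a cyclic permutation $\pi$ of $\{1,\dots,h\}$ and edge-disjoint paths of positive length from $t_i$ to $s_{\pi(i)}$ whose interiors partition $U$. The two ends of a path may coincide.
\end{lemma}

\begin{proof}
The edgeless graph $F$ on $V(\Gamma)\setminus U$ is $(k_0,\ell)$-extendable. We repeatedly add to $F$ a path from some $t_i$ to some $s_j$ with $j\neq i$, and replace the pairs $(s_i,t_i)$ and $(s_j,t_j)$ by $(s_i,t_j)$.

If $h\geq4\ell$, choose $\ell$ of the $t_i$. At most $3\ell$ of the $s_j$ have a chosen index, or are equal or adjacent in $F$ to a chosen vertex. So a single new edge does the job.

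If $2\leq h<4\ell$, split the indices into two classes of size at least $h/3$. At each $t_i$ of the first class and each $s_j$ of the second, grow a pendant edge followed by a binary tree of depth $\lceil\log_2(4\ell/h)\rceil$. This takes at most $16\ell$ vertices and gives at least $\ell$ leaves for each class. Add an edge between leaves of different classes, and delete leaves until only the resulting path is left. All these paths together use at most $\sum_{h<4\ell}(2\log_2(4\ell/h)+4)\leq28\ell$ vertices of $U$.

When $h=1$, let $U'$ be the unused part of $U$. Theorem \ref{thm:ham} applies to $\Gamma[U']$ with $K=k_0/4$: sets of size at most $2\ell$ expand by extendability, and larger ones because $\Gamma$ is $\ell$-joined. Join distinct neighbours of $t_1$ and $s_1$ in $U'$ by a Hamilton path of $\Gamma[U']$.
\end{proof}

\subsection{Typical graphs}
Fix a small $\delta>0$. Until the end of the proof of Theorem \ref{thm:complete} we assume that $\log n\leq np^2\leq\delta^{-1}\log n$. Let $\eta>0$ be a small absolute constant, and choose positive constants
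\[
\gamma,\quad 1/C,\quad \rho,\quad \varepsilon,\quad \alpha,\quad \theta,\quad b,\quad \zeta
\]
in this order, each sufficiently small in terms of $\delta$, $\eta$ and its predecessors. Constants implicit in $O(\cdot)$ and $\Omega(\cdot)$ may depend on $\delta,\eta,\gamma,C$. Further dependence is shown by a subscript. Put
\[
q=\gamma\sqrt{\log n/n},\qquad d=qn,\qquad D=q^2n=\gamma^2\log n,\qquad N=qn^2,\qquad\lambda=q/n .
\]

We colour and orient the edges of $G\in\Gnp$ independently at random, obtaining oriented graphs $H_0,\dots,H_5$. A given dart lies in $H_i$ with probability $q_i$, where $q_1=\dots=q_4=q$, $q_5=500q$ and $2\sum q_i=p$. Let $G_i$ be the graph underlying $H_i$, and let $H_i^{-1}$ be the reverse of $H_i$. Write $e_i(X,Y)$ for the number of darts of $H_i$ from $X$ to $Y$, and put $D_5=10^6D$. The coloured graph is {\em typical} if the following hold.
\begin{itemize}
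\item[(P1)] All in-degrees and out-degrees of $H_i$ are $(1\pm n^{-1/5})q_in$. Any two vertices have at most $CD$ common neighbours, and all but at most $\frac\delta2\log n$ of these are common neighbours in $G_0$.
\item[(P2)] $\bigl|e_i(X,Y)-q_i|X||Y|\bigr|\leq C\sqrt{d|X||Y|}$ for all $X,Y\subseteq V$. If $X,Y\subseteq N_G(u)$ for some vertex $u$, the same holds with $D$ in place of $d$.
\item[(P3)] Every $X\subseteq N_G(u)$ with $|X|\leq d/D^2$ spans at most $10|X|$ edges.
\item[(P4)] For every $u$, at most $d/D^2$ vertices of $N_G(u)$ have fewer than $0.95D_5$ common neighbours with $u$ in $G_5$.
\item[(P5)] There is a set $E^*$ of at most $n^{1.2}$ edges such that, for $2\leq s\leq\log\log n$, any $s$ vertices span at most $2s-3$ edges of $G-E^*$.
\end{itemize}

\begin{lemma}\label{lem:typical}
The coloured graph is typical with probability $1-O(n^{-10})$.
\end{lemma}

\begin{proof}
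Chernoff's bound gives (P1), since $\gamma$ is small. For (P2) we use the Feige--Ofek bound in the form \cite[Theorem 5.2]{LR}: if a random graph on $k$ vertices has independent edges of probability at most $\Delta/k$, where $\Delta\geq c\log k$, then with probability $1-k^{-r}$ its adjacency matrix is within $O_{c,r}(\sqrt\Delta)$ of its mean in operator norm. Apply this to the two bipartite graphs encoding the darts $xy$ of $H_i$ with $x<y$ and with $x>y$. Do so first on $V$, and then on $N_G(u)$ after exposing the edges at $u$.

After the same exposure, (P3) fails at $u$ with probability at most
\[
\sum_{21\leq s\leq d/D^2}\binom{Cd}{s}(sp)^{10s}\leq\sum_{21\leq s\leq d/D^2} O\bigl((s/d)^4\bigr)^s=O(n^{-11}).
\]
A given set of $k=\lceil d/D^2\rceil$ neighbours violates (P4) with probability $e^{-\Omega(kD)}$, and there are $e^{O(k\log D)}$ such sets. Finally, the expected number of subgraphs with $s\leq\log\log n$ vertices and $2s-2$ edges is $n^{1+o(1)}$. With probability $1-e^{-n}$ there are fewer than $n^{1.1}$ edge-disjoint ones, and we let $E^*$ consist of the edges of a maximal such family.
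\end{proof}

We record two consequences of typicality. The first follows at once from (P2), and we refer to it as {\em mixing}. For $M\subseteq N_G(u)$ and $x>0$, all but $O(x^{-2}|M|/D)$ vertices of $N_G(u)$ have $q_i|M|\pm xD$ out-neighbours and $q_i|M|\pm xD$ in-neighbours in $M$, in each $H_i$. The same holds for $M\subseteq V$, with $V$ and $d$ in place of $N_G(u)$ and $D$.

Second, a family of dart-disjoint triangles of $G$, no two of which are reverses of each other, has $o(N)$ blossoms. Indeed, a blossom with $s-1$ corners gives a wheel with $s$ vertices and $2s-2$ edges. So it either has at least $\log\log n-1$ corners or uses an edge of $E^*$.

\section{Frames and shadows}

A {\em frame} consists of a set $\Lambda$ of darts, a face system $\sigma$ of $\Lambda$, and a partial gluing of $\Lambda$. At each vertex $v$ the partial gluing leaves $r_v\geq1$ tails, and hence $r_v$ heads, unglued. Each face is declared to be {\em ordinary}, {\em locked}, or a {\em hole}. Ordinary faces must be triangles.

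A {\em shadow} $S$ of the frame consists of a set $A$ of $3t$ further darts, no two with the same tail and the same head, and an extension of the partial gluing to a gluing of $\Lambda\sqcup A$. Let $a_v$ be the out-degree of $v$ in $A$. The $k_v=a_v+r_v$ new joints at $v$ are {\em loose}. A {\em state} is a pair $(S,B)$, where $B$ is a partition of $A$ into triangles such that $\sigma\cup B$ is proper. Let $\Phi(S)$ be the number of states with shadow $S$, and put
\[
w(S)=\frac{e^{-N/3}\lambda^t}{\prod_v(k_v-1)!}.
\]
For a given $B$ there are at most $\prod_v(k_v-1)!$ states. So $w$ essentially describes a random set of triangles, each present with probability $\lambda$, with uniformly random cyclic orders at the vertices.

A shadow is {\em solvable} if $\Lambda\sqcup A$ has a proper face system that contains the locked faces and whose other faces are triangles, except for at most one of length at most $8$. A shadow, or its set $A$, is {\em tame} if
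\begin{itemize}
\item[(T1)] each dart of $A$ lies in at most $D^+=(1+D^{-1/3})D$ triangles of $A$;
\item[(T2)] for $2\leq s\leq12$, any $s$ vertices span at most $2s-3$ darts of $A$;
\item[(T3)] $A$ is contained in the graph $H_1$ of some typical coloured graph.
\end{itemize}
A frame is {\em admissible} if there are a typical coloured graph $G$ and a graph $R$ on $V$ of maximum degree at most $\log n/\sqrt{\log\log n}$ such that the following hold.
\begin{itemize}
\item[(A1)] The darts of the frame are distinct darts of $G\cup R$. No face is locked, and $o(N)$ darts lie on holes.
\item[(A2)] Both darts of each edge of $G_0-R$ are in the frame and are glued to each other at both ends. An ordinary face containing such a dart lies entirely in $G_0-R$. These faces are called {\em soft}.
\item[(A3)] The ends of each dart of the frame have at least $D$ common neighbours in $G_0$.
\end{itemize}

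\begin{theorem}\label{thm:frame}
For every admissible frame, the sum of $w(S)\Phi(S)$ over all tame unsolvable shadows is at most $e^{-bN}$.
\end{theorem}

The proof modifies the frame step by step and keeps track of a potential. Take symbols $y_0,\dots,y_5$ and $z_0,\dots,z_5$, with indices modulo $6$, and let
\begin{equation}\label{eq:disc}
\begin{gathered}
P=\{(y_0,y_1,y_2),\ (y_2,y_3,y_4),\ (y_4,y_5,y_0)\},\\
T=\{(y_0,y_4,y_2)\},\qquad E=\{(y_i,y_{i+1},z_i):0\leq i\leq5\}.
\end{gathered}
\end{equation}
The darts of $P$ are those of $T$ and of the hexagon $y_0\dots y_5$. Let $J$ be the digraph formed by $T\cup E$. It has $12$ vertices and $21$ darts.

A vertex $u$ is {\em poor} in $A$ if, for $i=0$ or for $i=1$, there are fewer than $(1-\eta)dD^{10}$ labelled copies of $J$ in $A$ with $y_i=u$. An ordered pair $(u,v)$, or a dart $uv$, is {\em poor} in $A$ if fewer than $(1-\eta)D$ vertices $x$ satisfy $vx,xu\in A$.

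Let $X$ be a set of ordered pairs and $Y$ a set of vertices. Let $\F$ be the set of tame unsolvable shadows in which all members of $X\cup Y$ are poor. Put $\kappa=1/20$ and
\[
\beta(S)=D^te^{-2N/3},\qquad W=\sum_{S\in\F}w(S)\,\Phi(S)^{1+\kappa}\beta(S)^{-\kappa}.
\]

\begin{lemma}\label{lem:W}
{\rm(a)} If the frame is admissible, then $W\geq e^{-o(N)}\bigl(\sum_{S\in\F}w(S)\Phi(S)\bigr)^{1+\kappa}$.

{\rm(b)} There is $c_1=c_1(\eta)>0$ such that, for every frame, if each vertex lies in at most $2d/D$ pairs of $X$, then $W\leq\exp\bigl(o(N)-c_1(D|X|+d|Y|)\bigr)$.
\end{lemma}

\begin{proof}
(a) Each $A$ belongs to at most $\prod k_v!$ shadows, $\prod k_v=e^{o(N)}$, and $\lambda D=q^3$. Hence
\[
\sum_Sw(S)\beta(S)\leq e^{-N+o(N)}\sum_t\binom{n^2}{3t}q^{3t}\leq e^{o(N)}.
\]
Now apply H\"older's inequality.

(b) We first bound $\Phi(S)$ for tame $S$ by the entropy method of Linial and Luria \cite{LL}. Let $c_a$ be the number of triangles of $A$ through $a$, and let $\operatorname{tri}(A)=\frac13\sum c_a$. Take a uniformly random partition of $A$ into triangles. Give the darts independent uniform labels $x_a\in[0,1]$ and reveal their triangles in decreasing order of labels. The dart $a$ comes first in its triangle with probability $x_a^2$. Any other triangle through $a$ meets two further members of the partition, so it is still available with probability $x_a^6$. By Jensen's inequality,
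\[
\log\Phi(S)\leq\sum_{a\in A}\int_0^1x^2\log(1+c_ax^6)\,dx\leq t(\log D-3)+\frac{\operatorname{tri}(A)}{D}+o(N).
\]
In the last step we replaced the integrand by its tangent at $c_a=D$.

Let $H_1\supseteq A$ be as in (T3), and put $m_u=\max(d-a_u,0)$. By (P1) and (P2), applied in each neighbourhood, the following counts hold up to $o(DN)$. There are $DN/3$ triangles in $H_1$. They have $D(N-3t)$ incidences with darts of $H_1\setminus A$, and $q\sum m_u^2$ incidences with pairs of such darts. By inclusion--exclusion, $\operatorname{tri}(A)/D\leq3t-2N/3+\sum m_u^2/d+o(N)$. Therefore
\[
\Phi(S)/\beta(S)\leq\exp\Bigl(\sum_um_u^2/d+o(N)\Bigr).
\]

Let $\mathbf B$ contain each triangle on $V$ independently with probability $\lambda/(1+\lambda)$. A given set of $t$ triangles equals $\mathbf B$ with probability $\lambda^te^{-N/3+o(N)}$. Let $\mathcal E$ be the event that $\mathbf B$ is dart-disjoint and that all members of $X\cup Y$ are poor in its set of darts. By the Cauchy--Schwarz inequality,
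\[
W\leq e^{o(N)}\,\PP(\mathcal E)^{1/2}\Bigl(\E\prod_u e^{2\kappa m_u^2/d}\Bigr)^{1/2},
\]
where $a_u$ is now the number of triangles of $\mathbf B$ at $u$. Each triangle affects three factors, so Finner's inequality \cite{Fi} bounds the expectation by $\prod_u(\E e^{6\kappa m_u^2/d})^{1/3}$. This is $e^{O(n)}$ by Chernoff's bound, because $6\kappa<1/2$.

We bound $\PP(\mathcal E)$ by two applications of Janson's inequality. First count the choices of $(u,v)\in X$, a vertex $x$, and two distinct triangles of $\mathbf B$ containing $vx$ and $xu$. The mean is $(1+o(1))D|X|$. Given that one choice occurs, the expected number of occurring choices sharing a triangle with it is at most an absolute constant times $1+qd/D=2$. So $\PP(\mathcal E)\leq e^{-c\eta^2D|X|}$ for an absolute constant $c>0$.

Next, half of the vertices of $Y$ must be poor with the same index $i$. Fix $i$ and this set $Y'$. Count the copies of $J$ with $y_i\in Y'$, together with $21$ distinct triangles of $\mathbf B$ supplying their darts. The mean is $(1+o(1))|Y'|dD^{10}$. Any $s\geq2$ vertices of $J$ span at most $2s-3$ darts. So, given one choice, the expected number of choices overlapping it is at most an absolute constant times $\max_{s\geq2}n^{12-s}q^{24-2s}=D^{10}$. Thus $\PP(\mathcal E)\leq2^{|Y|+1}e^{-c\eta^2d|Y|}$. The two bounds together prove (b).
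\end{proof}

\section{Shortening the holes}

In this section we fix a frame and sets $X,Y$ with $W>0$. Let $\mu$ be the probability measure on $\F$ proportional to the terms of $W$. Given $S$, we choose the state $(S,B)$ uniformly. A vertex or dart is {\em weak} if it is poor with $\mu$-probability more than $\eta$. We assume that at most $\eta n$ vertices are weak. The letter $\xi$ denotes errors, not always the same, that are bounded for large $n$ by an absolute function of $\eta$ tending to $0$ with $\eta$.

The family $\F$ has the following closure property. {\em If $(S,B)$ is a state and $S\in\F$, then contracting some triangles of $B$ gives a shadow in $\F$.} Indeed, tameness and poorness survive the deletion of darts, and a solution of the contracted shadow would extend to one of $S$.

A {\em pattern} $Q$ is a family of boundedly many triangles whose vertices are fixed elements of $V$ or variables. Define $\mu*Q$ as follows. Sample $S$ from $\mu$, give the variables independent uniform values, and insert the corners of $Q$ one by one, each into a uniformly random loose joint at its vertex. An insertion splits a loose joint into two loose joints. The order of the insertions does not affect the distribution. We ignore the event, of probability $o(1)$, that a variable coincides with another vertex of $Q$.

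Suppose that $Q$ has $k$ triangles, $r$ variables and no parallel darts. A {\em copy} of $Q$ in $S$ is an injective map $\varphi$ from its vertices to $V$ that preserves the fixed vertices and takes its darts into $A$. Put
\[
x(S,\varphi)=D^k\,\PP\bigl(\varphi(Q)\subseteq B\mid S\bigr).
\]
Suppose that in each $S\in\F$ we have selected at most $(1+o(1))n^rq^{3k}$ copies. Let $\nu_Q$ give mass $\mu(S)/(n^rq^{3k})$ to each selected pair $(S,\varphi)$. We compare $\nu_Q$ with $\mu*Q$ by adding the inserted darts to $A$.

\begin{lemma}\label{lem:insert}
If $\int x\,d\nu_Q\geq1-\xi$, then $\int|x-1|\,d\nu_Q\leq\xi$, and $\mu*Q$ is within $\xi$ of $\nu_Q$ in total variation.
\end{lemma}

\begin{proof}
Let $(S,\varphi)$ be a selected pair with $x>0$, and let $S^-$ be obtained by contracting $\varphi(Q)$. Then $S^-\in\F$, $\Phi(S^-)=xD^{-k}\Phi(S)$ and $\beta(S^-)=D^{-k}\beta(S)$. The product of $w(S^-)$ and the probability of the right insertions is $\lambda^{-k}w(S)$. So $\mu*Q$ gives $(S,\varphi)$ the probability
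\[
n^{-r}(\lambda D)^{-k}x^{1+\kappa}\mu(S)=x^{1+\kappa}\nu_Q(S,\varphi).
\]
In particular $\int x^{1+\kappa}d\nu_Q\leq1$. Since $\nu_Q$ has total mass at most $1+o(1)$,
\[
\int\bigl(x^{1+\kappa}-(1+\kappa)x+\kappa\bigr)\,d\nu_Q\leq\xi .
\]
The integrand is non-negative. Outside any fixed neighbourhood of $1$ it is at least a positive multiple of $|x-1|+|x^{1+\kappa}-1|$. Both claims follow.
\end{proof}

\begin{lemma}\label{lem:expand}
Let $u_1v_1,\dots,u_jv_j$ be darts that are not weak, where $j\leq19$. Let $Q$ consist of the triangles $(x_i,u_i,x_i')$ and $(v_i,x_i,x_i'')$, where $x_i,x_i',x_i''$ are variables. Then $\mu*Q$ is unsolvable with probability $1-\xi$.
\end{lemma}

\begin{proof}
Here $n^rq^{3k}=D^{3j}$. If one of the darts is poor in $S$, select no copies. Otherwise choose for each $i$ exactly $\lceil(1-\eta)D\rceil$ values of $x_i$ with $v_ix_i,x_iu_i\in A$, and select all copies using these values. By (T1) there are at most $(1+o(1))D^{3j}$ of them.

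Given $B$, the value of $x_i$ determines $x_i'$ and $x_i''$ through the triangles of $B$ containing $x_iu_i$ and $v_ix_i$. Both maps are injective, and $x_i'\neq x_i''$ by (T2). So all but a fraction $o(1)$ of the choices give copies contained in $B$. Hence $\int x\,d\nu_Q\geq1-\xi$. Now apply Lemma \ref{lem:insert}, noting that $\nu_Q$ is supported on $\F$.
\end{proof}

The next lemma is our substitute for an absorber. It says that inserting $P$ and inserting $T\cup E$ produce almost the same random shadow.

\begin{lemma}\label{lem:exchange}
In \eqref{eq:disc}, let all symbols be variables, except that one $y_i$ may be a fixed vertex that is not weak. Then $\mu*P$ and $\mu*(T\cup E)$ can be coupled so that, with probability $1-\xi$, they give the same values to $y_0,\dots,y_5$ and produce the same shadow.
\end{lemma}

\begin{proof}
If no vertex is fixed, condition on the value of $y_0$, which is weak with probability at most $\eta$. By symmetry we may thus assume that $y_0$ or $y_1$ is a fixed vertex $u$ that is not weak.

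Consider a subdigraph of $J$ with $s$ vertices that is built from a dart at $u$ by repeatedly attaching a triangle along a dart. By tameness it has at most $(1+o(1))dD^{s-2}$ copies in $A$, and each extends to at most $(D^+)^{12-s}$ copies of $J$. So it has $(1\pm\xi)dD^{s-2}$ copies unless $u$ is poor. As $dD^{s-2}=n^{s-1}q^{2s-3}$, we may select all copies of each pattern below. Call a pattern {\em uniform} if it then satisfies the hypothesis of Lemma \ref{lem:insert}. For a pattern with $s$ vertices and $k$ triangles, this says that on average at least $(1-\xi)dD^{s-2-k}$ copies are contained in $B$. We make three observations about patterns inside $J$.

(i) A single triangle at $u$ is uniform, since $\E a_u\geq(1-\xi)d$.

(ii) Let $Q$ be uniform. Form $J'$ by attaching $j$ triangles along darts of $Q$. Form $Q'$ by adding to $Q$ one triangle along each of the $2j$ new darts of $J'$. Then $Q'$ is uniform. Indeed, by Lemma \ref{lem:insert} and the counts above, on average at least $(1-\xi)dD^{s+j-2-k}$ copies of $J'$ have their copy of $Q$ contained in $B$. For such a copy, the $j$ attached triangles are not in $B$. Add the triangles of $B$ through the $2j$ new darts one at a time. By (T2), the digraph built so far is always induced, so each of them brings a new vertex. We obtain a copy of $Q'$ contained in $B$. Since $Q'$ has $s+3j$ vertices and $k+2j$ triangles, we have the required number of copies.

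(iii) The three triangles attached along the darts of a triangle at $u$ form a uniform pattern. The proof is the same, starting from the $(1-\xi)dD$ triangles of $A$ at $u$ that are not in $B$.

If $u=y_0$, then $P$ is uniform by (iii), and $T\cup E$ is uniform by (i) and (ii). If $u=y_1$, then $P$ is uniform by (i) and (ii). Also (iii), applied to $(y_0,y_1,y_2)$, gives the pattern consisting of $T$ and two triangles of $E$, and then (ii) gives $T\cup E$.

By Lemma \ref{lem:insert} the two distributions are within $\xi$ of $\nu_P$ and $\nu_{T\cup E}$. After forgetting the $z_i$, the measure $\nu_{T\cup E}$ is at most $(D^+/D)^6\nu_P$. Both have total mass $1\pm\xi$, so they are within $\xi$ of each other.
\end{proof}

\begin{lemma}\label{lem:shorten}
Let $L$ be a set of darts with $6\leq|L|\leq19$. Suppose that it consists of entire holes, each of length at least $3$, and possibly one segment of ten consecutive darts of a longer hole. Suppose that neither these darts nor their ends are weak. Then we can add boundedly many unglued darts to the frame and change the face system as follows. The holes in $L$ disappear, and the segment is replaced by a walk of at most nine new darts. If there is no segment, one hole of at most eight new darts is created instead. All other new darts, and the darts of $L$, lie on ordinary or locked triangles. No other face changes.

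The vertices of the new walk or hole, other than the ends of the segment, are distinct variables. There is an absolute constant $c_2>0$ such that, for at least a fraction $c_2$ of the assignments of all variables, the new frame has potential at least $c_2W$.
\end{lemma}

\begin{proof}
A {\em scheme} is a pattern $Q$, now with parallel darts allowed, and a family $\LL$ of dart-disjoint triangles made of darts of $Q$. It is {\em valid} if, when $\LL$ is locked as well, $\mu*Q$ is unsolvable with probability $1-\xi$. Let $y_0,\dots,y_5$ be distinct symbols as in Lemma \ref{lem:exchange}, possibly occurring in $Q$. A valid scheme can be extended in two ways, each time with new darts.

{\em Rule 1. Add $T\cup E$ to $Q$, with new variables $z_i$, and add $P$ to $\LL$.} Adding $P$ to both $Q$ and $\LL$ preserves validity, as we see by contracting $P$. We may insert $P$ before the rest of $Q$, and Lemma \ref{lem:exchange} lets us insert $T\cup E$ instead. So the new scheme is valid. Its new unlocked darts form the six paths $y_{i+1}z_iy_i$.

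{\em Rule 2. Add $P'\cup T$ to $Q$ and add $P\cup T'$ to $\LL$}, where $P'$ and $T'$ are obtained from $P$ and $T$ by shifting indices by one. Both families use the same twelve darts. By Lemma \ref{lem:exchange}, both $\mu*(P\cup T')$ and $\mu*(P'\cup T)$ can be coupled with $\mu*(T\cup T'\cup E)$. So the new scheme is valid as before. At each $y_i$, the corners of $P'\cup T$ and of $P\cup T'$ differ by a transposition.

We now build a valid scheme together with a face system $\sigma'$ on the darts of the frame and of $Q$. It will contain $\LL$. Start with the pattern of Lemma \ref{lem:expand} for the darts $u_iv_i$ of $L$. Make each $(u_i,v_i,x_i)$ an ordinary face, and replace $u_iv_i$ on its hole by $u_ix_i'x_ix_i''v_i$.

If $y_0\dots y_5$ is a walk on a hole, Rule 1 shortens it by three: its five darts form ordinary triangles with the paths $y_{i+1}z_iy_i$, and it is replaced by $y_0z_5y_5$. Go along the holes of $L$ and along the segment. At each occurrence of a fixed vertex, other than the two ends of the segment, apply this to the vertex, the three variables before it and the two after it. Each hole of $L$ regains its original length, the segment gets length $13$, and all their vertices except the two ends are variables.

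Next merge these pieces into one. To merge two of them, apply Rule 1 to consecutive variables $y_0,y_1,y_2$ of the first and $y_3,y_4,y_5$ of the second. Four darts go into ordinary triangles and are replaced by $y_0z_5y_5$ and $y_3z_2y_2$, so the total length is unchanged.

Now shorten the remaining piece repeatedly by three. If it is closed, we can stop at either of two lengths in $\{3,\dots,8\}$, and otherwise at either of two lengths in $\{4,\dots,9\}$. The two lengths have different parities. Choose the one for which the permutations $\sigma'$ and $\sigma\cup Q$ have the same sign. These two face systems differ by a permutation of the corners at each vertex, and this permutation is odd at an even number of vertices. Two applications of Rule 2, sharing five new variables, change the parity at any two given vertices and nowhere else. So we can make it even everywhere. The size of the final scheme is bounded by an absolute constant.

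We claim that, for every state $(S,B)$, after the random insertion of $Q$ the system $\sigma'\cup B$ is proper with probability at least an absolute constant $c>0$. Insertions at different vertices are independent, so consider one vertex $v$. Call a corner of $\sigma$ {\em marked} if it contains a dart of $L$. Suppose first that there is no marked corner at $v$. The corners of $Q$ appear at $v$ in a uniformly random cyclic order, and $\sigma'$ re-pairs them by a fixed even permutation. Every even permutation of a finite set is a product of two cyclic permutations of the whole set \cite{Be}. So at least one cyclic order gives a single cycle.

Otherwise, the marked corners cut the cycle of $(S,B)$ at $v$ into at most $20$ intervals. With probability bounded below, all corners of $Q$ fall into the interval with the most loose joints, and their order is then uniform. Regard everything outside this interval as one further corner. Every re-paired corner of $\sigma'$ contains a dart of $Q$. Hence, under $\sigma'$, each of the other intervals lies between two darts of $Q$ and can be contracted. We are left with a fixed re-pairing of the corners of $Q$ and the further corner. It is even, since the resulting number of cycles is odd. The claim follows as before.

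Fix the values of the variables. Take as the new frame the old one together with the darts of $Q$, the face system $\sigma'$ and the additional locked faces $\LL$. An outcome $S^+$ of $\mu*Q$ is a shadow of this frame, with the same set $A$ as the shadow $S$ from which it came. Its probability is $w(S^+)\Phi(S)^{1+\kappa}\beta(S)^{-\kappa}/W$. If $S^+$ is unsolvable, let $f$ be the proportion of the states $(S,B)$ for which $\sigma'\cup B$ is proper in $S^+$; otherwise let $f=0$. The new potential is at least $W\,\E f^{1+\kappa}\geq W(\E f)^{1+\kappa}$. The average of $\E f$ over all assignments is at least $c-\xi\geq c/2$, which proves the lemma.
\end{proof}

\section{Moving the holes}

Lemma \ref{lem:shorten} does not apply at weak vertices and darts. We now show how to remove the holes from such places permanently. Fix an admissible frame, with its graphs $G$ and $R$. The word {\em soft} always refers to this initial frame, and a soft face is {\em intact} until it is declared to be a hole.

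We shall {\em serve} some vertices and edges, and declare some edges {\em touched}. An edge of $G\cup R$ is {\em blocked} if it belongs to $R$, is touched, or has a served end, or if it lies on a soft face with a touched edge or a served vertex. An edge of $G_0$ that is not blocked is {\em free}. An edge of $G\cup R$ is {\em active} if neither it nor its ends have been served. The {\em load} of a pair $uv$ is the number of blocked edges among $ux,vx$, where $x$ runs over $N_G(u)\cap N_G(v)$. We maintain three invariants.
\begin{itemize}
\item[(I1)] Every active edge has load at most $\varepsilon D$, and every unserved vertex is incident with at most $\varepsilon d$ blocked edges.
\item[(I2)] Each dart of a free edge lies on a hole or on an intact soft face.
\item[(I3)] No hole contains a served vertex or a dart of a served edge.
\end{itemize}

Let $uv$ be a dart of a hole, and let $ux$ and $vx$ be free. To {\em cover $uv$ through $x$}, declare the soft faces at $ux$ and $vx$ to be holes. Then apply Lemma \ref{lem:corner} three times to make $(u,v,x)$ a face, and declare it ordinary. For the dart $c$ in that lemma we take $xv$ or $ux$, so only corners of holes are re-paired, in a way that does not depend on the state. The edges $ux$ and $vx$ become touched. The family $\F$ is unchanged and every state remains a state. So $W$ does not decrease.

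To {\em serve an active edge}, declare it touched, and turn its intact soft faces without served vertices into holes. Then cover each of its darts that lies on a hole through a uniformly random admissible vertex $x$. By (A3) and (I1) there are at least $D/2$ choices. Serving a vertex is described in the next lemma. In it, $h^0_u$ denotes the number of corners of holes at $u$ in the initial frame.

\begin{lemma}\label{lem:vertex}
Suppose that the invariants hold, $W>0$, and all darts of holes are darts of $G$ from the initial frame. There is a randomized procedure that, with probability $1-o(1/n)$, removes all holes from a given unserved vertex $u$. With $h=h_u^0+\rho d$, it creates $O(h)$ darts of holes and multiplies $W$ by at least $\rho^{O(h)}$. It touches only edges inside $N_G(u)$. They are picked one at a time, and the conditional probabilities of picking a given edge add up to $O_\rho(1/D)$.
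\end{lemma}

\begin{proof}
Let $V'$ be the set of $z\in N_G(u)$ such that $uz$ is active and has a dart in the initial frame. Let $F\subseteq V'$ consist of those $z$ for which $uz$ is free, so that $|F|\geq d$. Let $\Gamma$ be the graph of those free edges inside $V'$ that do not lie on a soft face at $u$. By (A3) and (I1), every $z\in V'$ has at least $D/2$ neighbours in $F$ in $\Gamma$.

Colour $F$ at random with $\lceil C/\rho\rceil$ colours. A given vertex has fewer than half the expected number of neighbours in some colour with probability $e^{-\Omega_\rho(D)}$, and this event depends on $O(D^2)$ others. By the Local Lemma there is a colouring without such vertices. Its smallest class $U$ has $|U|\leq\rho d$, and every $z\in V'$ has $\Omega(\rho D)$ neighbours in $U$. Since $\Gamma$ has degrees $O(D)$, we get $|U|=\Omega(\rho d)$.

Form $\Gamma'\subseteq\Gamma$ as follows. Every $z\in V'$ picks $100k_0$ distinct random neighbours in $U$. In addition, every edge is picked with probability $\rho^{-4}/D$. The edges of $\Gamma'$ become touched. We claim that, with probability $1-o(1/n)$, $\Gamma'$ has $O(\rho^{-4}d)$ edges and satisfies the hypotheses of Lemma \ref{lem:link} with $\ell=\lceil\rho^3d\rceil$.

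The number of edges follows from Chernoff's bound. By (P2) and (I1), two disjoint $\ell$-sets are joined by at least $\rho^3D\ell/2$ edges of $\Gamma$. All are missed with probability at most $e^{-\ell/2\rho}$, and there are $e^{O(\ell\log(1/\rho))}$ pairs of sets. So $\Gamma'$ is $\ell$-joined. Now suppose that $s\leq2\ell$ vertices make all their picks in a set of $k_0s$ vertices. If $s\leq d/D^3$, this contradicts (P3). Otherwise fix the two sets. By (P2), the proportion of the neighbours in $U$ that lie in the second set, averaged over the first set, is
\[
O\Bigl(\frac{s}{\rho d}+\frac1{\rho\sqrt D}\Bigr)\leq(s/d)^{1/7}.
\]
So the event has probability at most $(s/d)^{100k_0s/7}$, while there are $O(d/s)^{(k_0+1)s}$ pairs of sets. This proves the claim.

Turn the soft faces at the edges $uz$, $z\in U$, into holes. The number $h'$ of corners of holes at $u$ now satisfies $|U|\leq h'=O(h)$. Consider a state, and remove these corners from the cycle at $u$. Each remaining path starts with a dart $us$ of a hole and ends with a dart $tu$ of a hole, where $s,t\in V'$. Every $z\in U$ gives a path with $s=t=z$. Apply Lemma \ref{lem:link} to the ends $(s_i,t_i)$ of the other paths. If each step $zz'$ of the resulting paths is turned into a corner $(zu,uz')$, we again have a single cycle at $u$.

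The set of steps consists of $h'$ darts of $\Gamma'$, so there are at most $\rho^{-O(h')}$ possibilities for it. Fix one that works for a set of states of $\mu$-measure $\rho^{O(h')}$, and make these corners. For each step $zz'$, turn the soft faces at the edge $zz'$ into holes. Then make $(z,u,z')$ an ordinary face by applying Lemma \ref{lem:corner} at $z$ and at $z'$, with $c=zz'$. By Jensen's inequality, $W$ is multiplied by at least $\rho^{O(h')}$.
\end{proof}

These operations preserve (I2) and (I3), because a soft face with a served vertex is never turned into a hole. To preserve (I1), we serve vertices and edges before they run out of room. This idea comes from the theory of non-blocking networks \cite{FFP}.

A {\em task} is an edge of $G$, of weight $1$, or a vertex, of weight $\theta d$. We write $\|\T\|$ for the weight of a set of tasks. A {\em request} is a set of tasks. It is {\em answered} when its vertices are served and its edges are no longer active. Each request may depend on everything that happened earlier, and just before it at most $18$ of its edges may be touched.

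\begin{lemma}\label{lem:online}
There is a strategy with the following property, which holds with probability $1-o(1)$. The strategy first serves the edges of $R-G$. It then answers requests as long as their total weight is at most $\theta^2N$. It maintains {\rm(I1)}, and the weight of the tasks served is always at most twice the weight requested.
\end{lemma}

\begin{proof}
A vertex is {\em adjacent} to the edges inside its neighbourhood. An edge $uv$ is {\em adjacent} to $ux$ and $vx$ for all $x\in N_G(u)\cap N_G(v)$. Thus serving a task picks only adjacent edges, each with probability $O_\rho(1/D)$.

Let $\T$ be a set of tasks. An edge is {\em crowded} if it belongs to $\T$ or at least $\alpha D$ tasks of $\T$ are adjacent to it. Let $M_v$ be the set of $x\in N_G(v)$ such that
\begin{itemize}
\item[(a)] $vx$ is crowded or shares a soft face with a crowded edge, or
\item[(b)] $x\in\T$, or $vx$ lies on a soft face whose third vertex is in $\T$.
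\end{itemize}
We say that $\T$ {\em threatens} $v$ if $|M_v|>\alpha d$. It threatens an edge $vz$ of $G$ if it threatens neither end, and $z$ has more than $\varepsilon D/10$ neighbours in $M_v$ or $v$ has more than $\varepsilon D/10$ neighbours in $M_z$.

{\em Claim. If a set of tasks grows to $\T$, where $\|\T\|\leq2\theta^2N$, then the tasks threatened at some time have total weight at most $\|\T\|/10$.}

Let $\T$ contain $i$ edges and $j\leq2\theta n$ vertices. By mixing, all but $O_\alpha(j/d)$ vertices have at most $\alpha^2d$ neighbours in $\T$. Mixing in their neighbourhoods shows that $O_\alpha(jd/D)$ edges have $\alpha D/2$ or more adjacent vertices in $\T$. By (P1), $O_\alpha(i)$ edges have $\alpha D/2$ or more adjacent edges in $\T$. So there are $O_\alpha(i+jd/D)$ crowded edges. Case (b) contributes at most $3|N_G(v)\cap\T|$ to $|M_v|$. Hence $O_\alpha(i/d+j/D)$ vertices are threatened, and $\sum|M_v|=O_\alpha(i+jd)$. For each $v$, apply mixing to the last value of $M_v$ that had size at most $\alpha d$. This shows that $O_\alpha((i+jd)/D)$ edges are ever threatened. Since $\theta$ is small, the claim follows.

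The strategy maintains sets $\T_0\supseteq\T_1\supseteq\cdots$, initially empty. A request is added to $\T_0$. Then, as long as some $\T_j$ threatens a task outside $\T_{j+1}$, this task is added to $\T_0,\dots,\T_{j+1}$. If $r$ is the weight requested so far, then always
\[
\|\T_j\|\leq2\cdot4^{-j}r .
\]
Indeed, if this holds before an addition, then after it the claim gives $\|\T_0\|\leq r+\frac1{10}\sum_{i\geq0}2\cdot4^{-i}r\leq2r$, and $\|\T_j\|\leq\frac1{10}\sum_{i\geq j-1}2\cdot4^{-i}r\leq2\cdot4^{-j}r$ for $j\geq1$. In particular the additions stop. The {\em level} of a task is the largest $j$ for which it lies in $\T_j$. We serve the new members of $\T_0$ in decreasing order of level, skipping edges that are no longer active.

Call a random pick of an edge {\em early} if at most $3\alpha D$ vertices and edges adjacent to it have been served, counting the current one. The load of a fixed pair can be affected by picks of only $O(D)$ edges, and each pick adds at most $5$ to it. The conditional probabilities of early picks of these edges add up to $O_\rho(\alpha D)$. By the martingale form of Chernoff's bound, early picks add more than $\varepsilon D/10$ to the load with probability at most $O_\rho(\alpha/\varepsilon)^{\varepsilon D/100}\leq n^{-3}$. In the same way, early picks block more than $\varepsilon d/10$ edges at a fixed vertex with probability at most $n^{-3}$. Assume that none of these events occurs and that Lemma \ref{lem:vertex} never fails.

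While $R-G$ is being served, all picks are early because $R$ has degrees $o(D)$. So (I1) holds at that stage. Suppose now that we are serving level $j$, and let $\T'$ be the value of $\T_0$ before the current request. All tasks served so far lie in $\T'\cup\T_j$. Unserved vertices and active edges lie outside $\T'\cup\T_{j+1}$, so neither $\T'$ nor $\T_j$ threatens them. An edge picked at a time when the pick was not early is crowded for $\T'$ or for $\T_j$. Hence an active edge has load at most $4\varepsilon D/10+\varepsilon D/10+o(D)$, and an unserved vertex meets at most $2\alpha d+\varepsilon d/10+o(d)$ blocked edges. This proves (I1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:frame}]
Suppose that the sum exceeds $e^{-bN}$. Start with $X=Y=\varnothing$, so that $W\geq e^{-2bN}$ by Lemma \ref{lem:W}(a). We run the strategy of Lemma \ref{lem:online}. The first request consists of all edges of $G$ that have a dart on a hole. Once it is answered, every dart of a hole belongs to a blocked edge of $G_0-R$. This stays true apart from the darts of holes created by Lemma \ref{lem:shorten}, which we call {\em stray}. There will be at most nine of them at any time, consecutive on one hole. Before each later request we cover them, and we add the edges so touched to the request. We repeatedly perform the first of the following steps that applies.
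\begin{enumerate}
\item If some vertex $u\notin Y$ is weak, add it to $Y$ and request it.
\item If some dart $uv$ of a hole is weak, add $(u,v)$ to $X$. Request the edge $uv$ if it is in $G$, and request each of $u,v$ that now lies in at least $d/D$ pairs of $X$.
\item Otherwise apply Lemma \ref{lem:shorten}, as described next.
\end{enumerate}

To choose $L$, go through the holes, starting with the one containing the stray darts. Take each entirely if its length is at most ten. Otherwise take ten consecutive darts of it, including its stray darts. Stop when at least ten darts have been taken or no hole is left. Every hole has length at least three, since a face formed by the two darts of an edge of $G_0-R$ cannot occur in a state.

Choose the values of the variables so that the new stray darts avoid served vertices, are neither pairs of $X$ nor darts of $G\cup R$, and can each be covered through at least $D$ vertices. This excludes only a fraction $O(\varepsilon)<c_2$ of the assignments. Indeed, at most $2\theta n$ vertices are served. If $v$ is unserved, then by mixing all but $o(n)$ vertices have at least $2D$ common neighbours with $v$ in $G_0$. By (I1), only $O(\varepsilon d^2)=O(\varepsilon Dn)$ paths of length two from $v$ contain a blocked edge.

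Step (3) preserves the invariants. No hole ever returns to a vertex of $Y$ or to a pair of $X$, and each vertex lies in at most $2d/D$ pairs of $X$.

Put $Z=D|X|+d|Y|$. As long as $Z\leq\theta N/3$, we have requested at most $2Z/d$ vertices and $o(N)$ edges, of total weight at most $2\theta Z+o(N)\leq\theta^2N$. Also $|Y|\leq\eta n$. So Lemmas \ref{lem:shorten} and \ref{lem:online} apply, and we fix an outcome in which the strategy does not fail. It has served at most $4Z/d+o(n)$ vertices and $4\theta Z+o(N)$ edges. Counting the initial ones, the number of darts of holes created outside step (3) is therefore $O(\rho Z)+o(N)$. Each step (3) with $|L|\geq10$ decreases the number of darts of holes, so there are $O(\rho Z)+o(N)$ such steps. Enlarging $X$ or $Y$ multiplies $W$ by at least $\eta$, and this happens $o(N)$ times. By Lemmas \ref{lem:shorten}, \ref{lem:vertex} and \ref{lem:W}(b),
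\[
-2bN-O\bigl(\rho\log(1/\rho)\bigr)Z-o(N)\leq\log W\leq-c_1Z+o(N).
\]
Hence $Z\leq5bN/c_1<\theta N/4$. Since a step increases $Z$ by at most $d$, the bound $Z\leq\theta N/3$ never fails.

It follows that steps (1) and (2) occur finitely often. So we reach step (3) with fewer than ten darts on holes and with $W>0$. After at most one more application of Lemma \ref{lem:shorten} there is at most one hole, of length at most $8$, and still $W>0$. Then some unsolvable shadow has a state. But $\sigma\cup B$ is a solution of this shadow, a contradiction.
\end{proof}

\section{Genus of random graphs}

To apply Theorem \ref{thm:frame} we must find many states inside a typical graph. We surround the triangles of $B$ by further triangles, which determine their cyclic order at each vertex. A {\em core} $K$ consists of the following.
\begin{itemize}
\item A family $B$ of $t$ dart-disjoint triangles of $H_1$ whose set of darts $A$ is tame.
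\item For every dart $a=uv$ of $A$, a triangle $(v,u,z_a)$ with $uz_a\in H_2$ and $z_av\in H_3$.
\item Some {\em bridges}. A bridge goes from a dart $a\in A$ leaving a vertex $u$ to a dart $a'\in A$ entering $u$. A {\em short} bridge is the triangle $(z_a,u,z_{a'})$, where $z_{a'}z_a\in H_4$. A {\em long} bridge consists of four triangles $(x_i,u,x_{i+1})$, where $x_0=z_a$, $x_4=z_{a'}$, and the seven edges $ux_1,ux_2,ux_3$ and $x_ix_{i+1}$ are in $G_5$.
\end{itemize}
Each dart starts at most one bridge and ends at most one. If there are $s$ short and $j$ long bridges, we require that the $9t+s+7j$ edges named above be distinct and that $K$ be blossom-free. The corners of $B$ then lie in $f=3t-s-j$ fans of $K$, which we call the {\em main fans}. Each main fan will cost a factor $n^{O(1)}$ in our count, and the long bridges serve to make them rare.

\begin{lemma}\label{lem:core}
Let $G$ be typical and let $R$ have maximum degree at most $\log n$. There are $t=(1-o(1))N/3$, $s=(1-o(1))N$ and $j=o(N)$, with $f\leq\zeta N/D$, such that $G-R$ contains at least
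\[
D^{4t+s+4j}\,e^{-14N/3-o(N)}
\]
cores with these parameters.
\end{lemma}

\begin{proof}
Consider three hypergraphs whose vertices are darts. The first consists of the triangles of $H_1$. The second consists of the triangles $(v,u,z)$ with $uv\in H_1$, $uz\in H_2$ and $zv\in H_3$. The third consists of the triangles $(z,u,z')$ with $uz\in H_2$, $z'u\in H_3$ and $z'z\in H_4$. By (P1) and mixing, they are $(N,D)$-, $(3N,D)$- and $(3N,D)$-regular. Choose a matching in each by Lemma \ref{lem:nibble}.

Delete the triangles using an edge of $R$. From the first matching delete those with a dart that is on an edge of $E^*$, or lies in more than $D^+$ triangles of $H_1$, or whose reverse is not covered by the second matching. From the second and then the third matching, delete the triangles that are no longer attached as the definition of a core requires. Finally delete one bridge from each blossom. This removes $o(N)$ triangles and leaves a core without long bridges. A core obtained by $i=o(N)$ deletions arises in at most $\binom{O(DN)}{i}\leq D^ie^{o(N)}$ ways. So for some $t$ and $s$ we get $D^{4t+s}e^{-14N/3-o(N)}$ cores, each with $f=o(N)$.

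We now add long bridges one at a time while $f>\zeta N/D$. A vertex is {\em full} if it has been used at least $d$ times as $x_1$, $x_2$ or $x_3$, and we never use it in this way again. Let $M_v$ be the set of neighbours $x$ of $v$ in $G_5$ such that $x$ is full or $vx$ is an edge of $K$ or $R$. There are $o(n)$ full vertices, so $\sum|M_v|=o(N)$. Each vertex meets at most $(8+o(1))d$ edges of $K$ in $G_5$. So by mixing, $|M_v|\leq10d$ for all but $o(n/d)$ vertices.

For an edge $uz$ of $G$, call $x$ {\em usable} if it is a common neighbour of $u$ and $z$ in $G_5$ and lies outside $M_u\cup M_z$. Call $uz$ {\em good} if it has at least $0.9D_5$ usable vertices. By (P4) and mixing, all but $o(N/D)$ edges are good. Let $f_u$ be the number of main fans at $u$. At least $f/3$ main fans lie at vertices $u$ that have $f_u\geq f/2n$ and meet only $o(f_u)$ edges which are not good. Fix such a vertex.

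Discard the main fans at $u$ that end in an edge which is not good, and split the others into two halves. Take the vertices $z_a$ at which a bridge can leave a fan of the first half, and the vertices $z_{a'}$ at which a bridge can enter a fan of the second. Form $\Omega(f_uD/d)$ disjoint groups of $\lceil\zeta d/10D\rceil$ vertices of each kind.

By (P2), for each group there is a set $F$ of $\Omega_\zeta(d)$ vertices $x$ such that $ux$ is good and $x$ is usable for $uz$, for some $z$ in the group. By (P2) again, at least $70\%$ of the neighbours of $u$ in $G_5$ are usable for at least $100q|F|$ of the edges $ux$ with $x\in F$. So each pair of groups of different kinds is joined by $\Omega_\zeta(dD^2)$ long bridges. These join different fans, so they create no blossom. In total there are $\Omega_\zeta(\sum_uf_u^2D^4/d)=\Omega_\zeta(f^2D^4/N)$ choices for the next bridge.

During the $j$ steps, $f$ takes $j$ distinct positive values. Each final core arises in at most $j!$ ways. So the number of cores is multiplied by at least $\Omega_\zeta(D^4/N)^j\,j!=D^{4j}e^{-o(N)}$.
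\end{proof}

\begin{theorem}\label{thm:complete}
Let $\log n\leq np^2\leq\delta^{-1}\log n$. With probability $1-O(n^{-10})$, $G\in\Gnp$ has the following property. Let $G^*$ and $R$ be graphs on $V$, and let $\LL$ be a blossom-free family of dart-disjoint closed walks in $G^*$. Suppose that
\begin{itemize}
\item[\rm(a)] $R$ has maximum degree at most $\log n/\sqrt{\log\log n}$;
\item[\rm(b)] the darts of $G^*$ not used by $\LL$ are all darts of $G-R$ and some darts of $R$;
\item[\rm(c)] the ends of each of these darts have at least $\delta\log n$ common neighbours in $G$.
\end{itemize}
Then $G^*$ has an orientable 2-cell embedding in which the members of $\LL$ are faces and all other faces are triangles, except for at most one of length at most $8$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:typical} it suffices to bound the probability of the typical coloured graphs without this property. For each of them fix a counterexample $(G^*,R,\LL)$ and parameters $t,s,j$ from Lemma \ref{lem:core}. There are polynomially many triples of parameters, so fix one, and let $\mathcal B$ be the corresponding set of coloured graphs. We count pairs $(G,K)$, where $G\in\mathcal B$ and $K$ is a core in $G-R$ with these parameters.

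The bridges link the darts of $A$ into $f$ paths and some cycles. Along each of these, write down the vertices $z_a$ and the inner vertices $x_1,x_2,x_3$ of long bridges. For a path, add the head of its first dart at the beginning and the tail of its last dart at the end. The resulting {\em boundary walks} consist of the darts that are not in $K$ but whose reverses are. List the closed ones in order of length, settling ties and starting points by the lexicographic order on $A$. The {\em record} of $(G,K)$ consists of
\begin{enumerate}
\item the coloured graph $G-K$ obtained by deleting the edges of $K$;
\item the graph $R$, and its darts that remain after contracting $\LL$, with their gluing;
\item the list of boundary walks, with the inner vertices of long bridges marked;
\item the pairing of the ends of the open boundary walks given by the main fans.
\end{enumerate}
There are $e^{O(n\log^2n)}$ possibilities for (2), and the lengths of the closed walks form one of $e^{O(\sqrt N)}$ integer partitions. So there are at most $n^{3t+3j+O(f)}e^{o(N)}$ possibilities for (2)--(4). The graph $G-K$ has only $o(N)$ edges of colours $1,\dots,4$, whereas $(4+o(1))N$ are expected. Hence the probabilities of all possible graphs in (1) add up to at most $e^{-4N+o(N)}$. Also $\PP(G)=\PP(G-K)\,q^{9t+s+7j}e^{o(N)}$.

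Contract $\LL$ and $K\setminus B$ in $G^*$. The remaining darts form a set $\Lambda\sqcup A$. Every joint between two darts of $\Lambda$ pairs the darts of an edge of $G-K-R$, or is listed in (2), or pairs consecutive darts of a boundary walk. So the record determines $\Lambda$ and these joints, and we take them as a partial gluing. At a vertex not met by $B$ we omit one joint, chosen canonically on an edge of $G_1-R$, so that $r_v\geq1$. Now $(G,K)$ gives a tame shadow $S$. It is unsolvable, because a solution would extend to an embedding of $G^*$ as in the theorem. The record and $(S,B)$ determine $(G,K)$, up to the orientations of $7j$ edges.

We still need a face system on $\Lambda$. Fix one pair $(G,K)$ with the given record. By Lemma \ref{lem:nibble}, cover all but $o(N)$ darts of each of $H_0$, $H_0^{-1}$, $H_5$, $H_5^{-1}$ and $H_4^{-1}$ by dart-disjoint triangles. In $H_0^{-1}$ and $H_5^{-1}$ avoid the reverses of the triangles already chosen. Delete the triangles that use an edge of $R$ or a dart of $K$. Then delete one of the chosen triangles from each blossom that they form together with $K$. Only $o(N)$ triangles are deleted.

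The remaining triangles, together with $K$ and $\LL$, form a blossom-free family. Extend it to a proper face system of $G^*$ by linking the fans and the unused joints cyclically at each vertex. Declare the remaining triangles ordinary and the new faces holes. This gives an admissible frame on $\Lambda$; here (A3) follows from (c) and (P1). By item (4), $(S,B)$ is a state of this frame for every pair with the same record.

For these states, $1/w(S)\leq e^{N/3}\lambda^{-t}(d/e)^{3t}n^{O(f)}e^{o(N)}$. By Theorem \ref{thm:frame}, their number is at most $e^{-bN}$ times this bound. Comparing with Lemma \ref{lem:core}, we obtain
\[
\PP(\mathcal B)\,D^{4t+s+4j}e^{-14N/3}\leq e^{-4N}\,q^{9t+s+7j}\,n^{3t+3j}\cdot e^{-bN}e^{N/3}\lambda^{-t}(d/e)^{3t}\cdot n^{O(f)}e^{o(N)}.
\]
Substitute $s=3t-j-f$, $\lambda=q/n$ and $d=qn$. Up to the error factors, the left side is $\PP(\mathcal B)D^{7t+3j}e^{-14N/3}$ and the right side is $e^{-bN}D^{7t+3j}e^{-14N/3}$. Since $n^{O(f)}=e^{O(\zeta N)}$, we conclude that $\PP(\mathcal B)\leq e^{-bN/2}$.
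\end{proof}

We can now prove the two main theorems, which we state again.

\begin{restateA}
A.a.s., the following holds for all $m\geq1$ simultaneously. If every edge of $G(m)$ lies in at least two triangles, then
\[
g(G(m))=\biggl\lceil\frac{m-3n+6}{6}\biggr\rceil\quad\text{and}\quad
\widetilde g(G(m))=\biggl\lceil\frac{m-3n+6}{3}\biggr\rceil .
\]
\end{restateA}

\begin{proof}
The graph $K_5$ triangulates the M\"obius band, with five inner edges and a boundary pentagon. Suppose that $G(m)$ contains two disjoint copies of $K_5$. For $i\in\{0,1,2\}$, let $G^i$ be obtained by deleting the inner edges of the first $i$ copies. It suffices to embed each $G^i$ in an orientable surface so that the $i$ pentagons are faces and all other faces are triangles, except for at most one of length at most $8$. Indeed, filling the pentagons with M\"obius bands embeds $G(m)$ in a surface of Euler characteristic $2-h$, where
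\[
h\equiv i\pmod2\quad\text{and}\quad0\leq3h-(m-3n+6)\leq5 .
\]
The case $i=0$ gives the genus. The case $i\in\{1,2\}$ with the parity of $\lceil(m-3n+6)/3\rceil$ gives the non-orientable genus.

Write $p=m/\binom n2$. Let $m_0$ and $m_1$ correspond to $np^2=1.4\log n$ and $np^2=100\log n$, and take $\delta\leq10^{-3}$. The graph $G(m)$ is distributed as $\Gnp$ conditioned on an event of probability $\Omega(1/n)$. So an event of probability $1-O(n^{-9})$ in $\Gnp$ holds a.a.s.\ for all $m$ under consideration.

{\em Case $m\leq m_0$.} A.a.s.\ the first edge lies in no triangle of $G(\lceil n^{1.45}\rceil)$. Among the first $\lceil n^{1.45}\rceil$ edges, the expected number lying in no triangle of $G(m_0)$ is $n^{0.05+o(1)}$, and by the second moment method there a.a.s.\ is one. So the hypothesis never holds in this range.

{\em Case $m_0\leq m\leq m_1$.} Call an edge of $G(m_1)$ {\em low} if its ends have fewer than $\delta\log n$ common neighbours in $G(m_0)$. Its {\em cluster} consists of its ends and their common neighbours in $G(m_1)$. Given the presence of boundedly many edges, one of them is low with probability $O(n^{-1.39})$, and two are low with probability $O(n^{-2.78})$. The expected number of configurations witnessing that the clusters of two edges meet is $n^{2+o(1)}$. For a cluster meeting a copy of $K_5$ it is $n^{1/2+o(1)}$. So a.a.s.\ the clusters of low edges are disjoint from each other and from all copies of $K_5$. Moreover, $G(m_0)$ a.a.s.\ contains two disjoint copies of $K_5$, because $np^2\to\infty$.

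Suppose that every edge of $G(m)$ lies in two triangles. For each low edge $uv$ of $G(m)$ choose triangles $(u,v,x)$ and $(v,u,x')$ with $x\neq x'$. Let $\LL$ consist of these and of the $i$ pentagons. Let $R$ consist of their edges and the deleted inner edges. Theorem \ref{thm:complete} gives the required embedding of $G^i$.

{\em Case $m\geq m_1$.} Split the edges of $\Gnp$ at random into at most $\sqrt n$ layers, each distributed as $\mathcal G_{n,p'}$ with $100\log n\leq np'^2\leq400\log n$. With probability $1-O(n^{-9})$ the following hold. Every layer satisfies Theorem \ref{thm:complete} and has all degrees $(1+o(1))np'$. Any two vertices have at least $\log n$ common neighbours in every layer. By Janson's inequality, the first layer contains two disjoint copies of $K_5$. Delete the inner edges of $i$ of them, and embed the rest of the first layer as in the previous case.

Suppose that some layers have been embedded as required. Remove the exceptional face, and for each vertex remove a random triangular face at that vertex. The number of triangles removed at a given vertex is at most a sum of independent indicators of mean at most $4$. So we can choose the triangles so that this number is $O(\log n/\log\log n)$ everywhere. Let $\LL$ be the family of remaining faces, which is blossom-free, and let $R$ consist of the edges of the removed faces. Theorem \ref{thm:complete}, applied to the next layer, adds this layer to the embedding. After the last layer we have the required embedding of $G^i$.
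\end{proof}

\begin{restateB}
Let $G\in\Gnp$, where $p\geq 2\log n/n$ and $np^2=\frac32\log n+\frac32\log\log n+c_n$.
\begin{itemize}
\item[\rm(a)] If $c_n\to\infty$, then a.a.s.\ both bounds in \eqref{eq:euler} are attained.
\item[\rm(b)] If $c_n\to-\infty$, then a.a.s.\ neither of them is attained.
\end{itemize}
\end{restateB}

\begin{proof}
The expected number of edges lying in fewer than two triangles is
\[
\binom n2p\,\bigl((1-p^2)^{n-2}+(n-2)p^2(1-p^2)^{n-3}\bigr).
\]
It is $\Theta(e^{-c_n})$ when $np^2=\Theta(\log n)$. It tends to $0$ in case (a) and to infinity in case (b). Since $\Gnp$ is the random graph process stopped at an independent binomial time, (a) follows from Theorem \ref{thm:process}.

In case (b), $G$ is a.a.s.\ connected, and by the second moment method it a.a.s.\ has more than $20$ such edges. In any embedding, each of them lies on a face of length at least four. But an embedding attaining a bound in \eqref{eq:euler} satisfies $\sum_F(|F|-3)\leq5$, so its non-triangular faces have total length at most $20$.
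\end{proof}

It is natural to expect an analogue for the random bipartite graphs of \cite{JM1}, with quadrangles in place of triangles. We have not proved this.

\end{document}
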